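\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}

\title[Sharpness from decay of correlations]{Percolation of Gaussian fields: sharpness of the phase transition from decay of correlations alone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gaussian fields, percolation, sharp thresholds, monochromatic random waves}

\begin{abstract}
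We prove subcritical sharpness of level-set percolation for every stationary Gaussian field on $\Z^d$, and every continuous one on $\R^d$, $d \ge 2$, whose covariance is $O((\log |x|)^{-\gamma})$ for some $\gamma > 1$. We need no finite-range decomposition, spectral density, positivity or symmetry. This settles the cases of the monochromatic random waves and the Cauchy fields in all dimensions, which were left open by Muirhead. For algebraic and for logarithmic decay of correlations, our bounds on the subcritical connection probability have the best possible order.

The proof does not use randomised algorithms. It rests on a structure theorem for rare increasing events of the excursion sets: after a small increase of the level, such an event becomes much more likely once a small deterministic set is declared open.
\end{abstract}

\maketitle

\section{Introduction}

A phase transition in percolation is called \textit{sharp} if connection probabilities decay rapidly at every parameter below the percolation threshold, and not just far below it. For Bernoulli percolation this is the theorem of Menshikov \cite{men86} and Aizenman--Barsky \cite{ab87}. We study the same question for the excursion sets $\{f + \ell \ge 0\}$ of a stationary Gaussian field $f$.

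\smallskip
In the plane, duality gives access to a large class of fields \cite{mv20,mrv23}. In higher dimensions, sharpness was proved for the Gaussian free field by Duminil-Copin, Goswami, Rodriguez and Severo \cite{dgrs23}, and for a class of smooth fields with integrable correlations by Severo \cite{sev22}. For strongly correlated fields, the most general result we know is that of Muirhead \cite[Theorem 1.2]{mui24}; see \cite[Section 1.2]{cmn26} for a recent account. It concerns a class $\mathcal{F}_\alpha$ of fields which are sums of independent finite-range fields, the ranges above $t$ contributing variance $O(t^{-\alpha})$. For these fields it shows that subcritical connection probabilities are at most $e^{-cR^{s}}$ for every $s \in (0,\alpha) \cap (0,1]$, and that the percolation density is at least a power of $\ell - \ell_c$.

\smallskip
These proofs in higher dimensions reduce to a model built locally from independent variables, to which the decision-tree method of \cite{drt19} applies. Two basic families are singled out as open in \cite[Section 1.5]{mui24}. The first consists of strongly correlated real-analytic fields, which have no finite-range decomposition. The second consists of the monochromatic random waves, whose spectral measure is singular, so that they are not even moving averages of white noise. We give a different argument, which uses only a bound on the absolute value of the covariance.

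\subsection{Main result}
Let $f$ be a centred stationary Gaussian field on $\T \in \{\Z^d, \R^d\}$, $d \ge 2$, almost surely continuous if $\T = \R^d$. Write $K(x) = \E[f(0)f(x)]$ and normalise so that $K(0) = 1$. Let $|\cdot|$ be the sup-norm and $\Lambda_R = [-R,R]^d$. Our only hypothesis is the following.

\begin{assumption}[Decay of correlations]
\label{a:main}
There are $\gamma > 1$ and $C_0 > 0$ such that $|K(x)| \le C_0 (\log(2+|x|))^{-\gamma}$ for all $x \in \T$.
\end{assumption}

A set is \textit{$\ell$-open} if $f + \ell \ge 0$ on it. Paths are nearest-neighbour paths in $\Z^d$ and continuous paths in $\R^d$. For $R \ge 1$ let
\[ \theta_R(\ell) = \P\big[ \text{an $\ell$-open path joins $\Lambda_{1/2}$ to } \{|x| \ge R\} \big] , \qquad \theta(\ell) = \lim_{R \to \infty} \theta_R(\ell), \]
and let $\ell_c = \inf\{\ell : \theta(\ell) > 0\}$. This is the usual critical level. Indeed if $\theta(\ell) > 0$ and $\ell' > \ell$, then by compactness $\{f + \ell' > 0\}$ has an unbounded component with positive probability, and by stationarity one can ask that it contain the origin.

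\begin{proposition}[Non-triviality]
\label{p:nontriv}
Under Assumption \ref{a:main}, $-\infty < \ell_c < \infty$.
\end{proposition}

This was known for $\gamma > 3$ \cite{mui23}, and for $\gamma > 1$ under additional hypotheses which include a local-global decomposition of the field \cite{ms24}.

\begin{theorem}[Sharpness]
\label{t:main}
Suppose that Assumption \ref{a:main} holds. Then:
\begin{enumerate}
\item For every $\ell < \ell_c$ there is a $c_1 > 0$ such that, for all large $R$,
\begin{equation}
\label{e:log}
\theta_R(\ell) \le \exp\big( -c_1 (\log R)^\gamma \big) .
\end{equation}
If moreover $K(x) = O(|x|^{-\alpha})$ for some $\alpha > 0$, then for all large $R$,
\begin{equation}
\label{e:poly}
\theta_R(\ell) \le \begin{cases} \exp(-c_1 R^\alpha) & \alpha < 1, \\ \exp(-c_1 R/\log R) & \alpha = 1, \\ \exp(-c_1 R) & \alpha > 1. \end{cases}
\end{equation}
\item There are $c_2,c_3 > 0$ such that $\theta(\ell) \ge \exp( -c_2 (\ell - \ell_c)^{-c_3} )$ for all $\ell \in (\ell_c, \ell_c+1)$.
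\end{enumerate}
\end{theorem}

Let $\ell_c^\ast$ be the supremum of the levels $\ell$ at which the probability of an $\ell$-open path from $\Lambda_R$ to $\{|x| \ge 2R\}$ tends to zero as $R \to \infty$.

\begin{corollary}[Equality of critical parameters]
\label{c:equal}
Under Assumption \ref{a:main}, $\ell_c^\ast = \ell_c$. If $\T = \R^d$, then also $\ell_c \le 0$.
\end{corollary}
\begin{proof}
The crossing probability is at least $\theta(\ell)$, and at most $CR^d \theta_{R-1}(\ell)$ by a union bound. So \eqref{e:log} gives the equality. Now let $\T = \R^d$ and suppose that $0 < \ell < \ell_c$. The open sets $\{f + \ell > 0\}$ and $\{-f + \ell > 0\}$ cover a square of side $R$ in a coordinate plane, so one of them joins two opposite sides. Since $f$ and $-f$ have the same law, $1 \le CR \, \theta_{R-1}(\ell)$, contradicting \eqref{e:log}.
\end{proof}

We add three comments.

\begin{enumerate}
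\item The orders in \eqref{e:log} and \eqref{e:poly} cannot be improved under these hypotheses. Muirhead and Severo \cite[Section 1.1]{ms24} show that they are attained by planar fields with $K(x) \asymp (\log|x|)^{-\gamma}$ and $K(x) \asymp |x|^{-\alpha}$ respectively. Their logarithmic examples exist for every $\gamma > 0$, so super-polynomial subcritical decay is false in general when $\gamma \le 1$.

\smallskip
\item Fields in $\mathcal{F}_\alpha$ satisfy $K(x) = O(|x|^{-\alpha})$ by the Cauchy--Schwarz inequality. Hence \eqref{e:poly} contains the subcritical decay in \cite[Theorem 1.2]{mui24}, and improves its rate if $\alpha \le 1$. In contrast, our second item is weaker than the power law proved there for $\mathcal{F}_\alpha$, and is of interest only outside that class.

\smallskip
\item The large deviation bounds of \cite{ms24,cmn26} are stated in terms of $\ell_c^\ast$, or of a variant which asks for super-polynomial decay. Under Assumption \ref{a:main} both can now be replaced by $\ell_c$.
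\end{enumerate}

\subsection{Examples}

\subsubsection{Monochromatic random waves}
This is the field on $\R^d$ whose spectral measure is uniform on the unit sphere. Its covariance oscillates and is $O(|x|^{-(d-1)/2})$, so Theorem \ref{t:main} gives the following.

\begin{theorem}
For the monochromatic random wave on $\R^d$, $d \ge 2$, one has $\ell_c^\ast = \ell_c$. For every $\ell < \ell_c$ and large $R$, $\theta_R(\ell)$ is at most $e^{-c\sqrt{R}}$ if $d = 2$, at most $e^{-cR/\log R}$ if $d = 3$, and at most $e^{-cR}$ if $d \ge 4$.
\end{theorem}

In the plane $\ell_c = 0$ by \cite{mrv23}, but we know of no earlier stretched-exponential bound even there.

\subsubsection{Cauchy fields}
These are the real-analytic fields on $\R^d$ with $K(x) = (1 + \|x\|^2)^{-\alpha/2}$, $\alpha > 0$. They satisfy \eqref{e:poly} for all $d \ge 2$ and $\alpha > 0$. For $d \ge 3$ and $\alpha \le d$, sharpness had been proved only for their restrictions to sufficiently coarse lattices \cite{mui24}.

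\subsection{Overview of the proof}
Suppose that $\theta_R(\ell) \ge e^{-u}$ with $u$ large. We show that there is a \textit{deterministic} set $D$ of $e^{o(u)}$ unit cubes such that, if $D$ is declared open and the level is raised by $u^{-\delta}$, then the connection has probability $e^{-o(u)}$. A long path which is open outside $D$ contains a long open piece that starts next to $D$. By stationarity we obtain $\theta_{R'}(\ell + 2u^{-\delta}) \ge e^{-u/2}$ with $R' = Re^{-o(u)}$. This can be iterated at a summable cost in the level, and so a polynomial lower bound on $\theta_R(\ell)$ forces percolation at every higher level.

\smallskip
The existence of $D$ is a statement about general increasing events of the excursion set. It is of the type `a coarse threshold has a local cause', which for product measures goes back to \cite{kkl88,fri99}. Versions for rare events were conjectured by Kahn and Kalai \cite{kk07} and studied in \cite{kllm24}. Our proof does not use these results, and has three steps.

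\smallskip
First we tilt the Gaussian measure towards the event. The logarithmic gradient of the tilt is carried by a pivotal point, as in \cite{mrv23}. Because the field is bounded above at that point, the tilted measure is much more stable under noise than a general Lipschitz tilt would be.

Next we pass to a measure that satisfies a logarithmic Sobolev inequality, by minimising an energy which rewards entropy. If the event can be caused by a rare pattern at any one of many places, the minimiser selects one place. Such minimisers were studied by Rothaus \cite{rot81}, and we use them much as one cuts a graph along bottlenecks to find an expanding piece \cite{kvv04}.

Finally we write the new measure as a Brownian motion with F\"ollmer's drift \cite{fol85,leh13}, a device used by Eldan \cite{eld18} to compare measures with shifted Gaussians. The logarithmic Sobolev inequality makes unlikely pivotal points unpredictable, in the spirit of \cite{cha14,mrv23}, so they contribute little to the drift. The likely ones lie in a small deterministic set, which is $D$.

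\smallskip
The rates in Theorem \ref{t:main} come from a renormalisation argument in which Gaussian concentration is applied to weighted averages of the field. The role of capacity in such estimates is known from \cite{szn15,grs22,ms24}; our version needs no decomposition of the field.

\subsection{Open questions}
We do not prove a polynomial lower bound on $\theta(\ell)$ under Assumption \ref{a:main}, nor the mean-field bound $\theta(\ell) \ge c(\ell - \ell_c)$. We do not address supercritical sharpness. Our bounds also ignore cancellations in $K$, which are expected to give exponential decay for the planar monochromatic wave \cite{ms24}.

\subsection{Organisation of the paper}
Section \ref{s:sharp} deduces Proposition \ref{p:nontriv} and Theorem \ref{t:main} from the structure theorem, which is proved in Section \ref{s:boost}. The appendix states the standard Gaussian facts that we use.

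\subsection{Notation}
A \textit{unit cube} is a set $z + \Lambda_{1/2}$ with $z \in \Z^d$. Distances in $\R^d$ are in the sup-norm, and $\|\cdot\|$ is the Euclidean norm. We set $\kappa(r) = \sup_{|x| \ge r} |K(x)|$. The standard Gaussian measure on $\R^n$ is $\G$, and $\Ent_\mu(\phi) = \int \phi \log \phi \, d\mu - \int \phi \, d\mu \, \log \int \phi \, d\mu$. Constants $c, C > 0$ may change from line to line. Probability spaces are complete, so that connection events are measurable. Assumption \ref{a:main} is in force throughout.

\section{Sharpness of the phase transition}
\label{s:sharp}

\subsection{Preliminaries: Boosting rare events}
The structure theorem reads as follows.

\begin{proposition}[Boosting]
\label{p:boost}
There is a $\delta \in (0,1/2)$, depending only on $\gamma$, such that for every $\ell_\ast \ge 0$ there is a $u_0$ with the following property. Let $u \ge u_0$ and $\ell \ge -\ell_\ast$. Let $\Pi$ be any family of non-empty subsets of a finite set $V \subset \T$, and suppose that
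\[ \P[ \text{some $\pi \in \Pi$ is $\ell$-open} ] \ge e^{-u} . \]
Then there is a deterministic union $D$ of at most $\exp(u^{1-\delta})$ unit cubes such that
\[ \P[ \text{$\pi \setminus D$ is $(\ell + u^{-\delta})$-open for some $\pi \in \Pi$} ] \ge \exp(-u^{1-\delta}) . \]
\end{proposition}

It is essential that $u_0$ depends on neither $V$ nor $\Pi$.

\subsection{The one-step inequality}

\begin{proposition}
\label{p:step}
For every $\ell_\ast \ge 0$ there is a $u_1$ such that, if $u \ge u_1$, $\ell \ge -\ell_\ast$ and $R' := R \exp(-4u^{1-\delta}) \ge 1$, then
\[ \theta_R(\ell) \ge e^{-u} \quad \implies \quad \theta_{R'}(\ell + 2u^{-\delta}) \ge e^{-u/2} . \]
\end{proposition}

\begin{proof}
Put $N = \exp(2u^{1-\delta})$ and $\ell' = \ell + 2u^{-\delta}$. We first find a union $D$ of at most $N$ unit cubes such that, with probability at least $1/(2N)$,
\begin{equation}
\label{e:almost}
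\text{some path from $\Lambda_{1/2}$ to $\{|x| \ge R\}$ is $\ell'$-open outside the $1$-neighbourhood of $D$.}
\end{equation}
If $\T = \Z^d$, apply Proposition \ref{p:boost} to the family of such paths inside $\Lambda_{R+1}$. If $\T = \R^d$, choose $\eta \in (0,1)$ so that, outside an event of probability $e^{-2u}$, we have $|f(x) - f(y)| \le u^{-\delta}/2$ whenever $x,y \in \Lambda_{R+1}$ and $|x-y| \le \eta$. Let $V = \eta\Z^d \cap \Lambda_{R+1}$. To each path in $\Lambda_R$ from $\Lambda_{1/2}$ to $\partial \Lambda_R$ associate the set of points of $V$ within distance $\eta$ of it, and let $\Pi$ be the family of these sets. Some member of $\Pi$ is $(\ell + u^{-\delta}/2)$-open with probability at least $e^{-u} - e^{-2u} \ge e^{-2u}$. Apply Proposition \ref{p:boost} with $2u$ in place of $u$, and use the modulus of continuity again. This gives \eqref{e:almost} with probability at least $1/N - e^{-2u} \ge 1/(2N)$.

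\smallskip
Let $\mathcal{Z}$ consist of the origin and the points of $\Z^d$ within distance $2$ of $D$. Then $|\mathcal{Z}| \le 7^d N$, and the unit cubes centred in $\mathcal{Z}$ cover $\Lambda_{1/2}$ and the $1$-neighbourhood of $D$. Put $r = R/|\mathcal{Z}|$. Since $R' = R/N^2 \ge 1$, we have $r - 3 \ge R'$ for large $u$. By the pigeonhole principle there is an $s \in [0,R-r]$ such that no $z \in \mathcal{Z}$ has $s < |z| < s + r$.

Stop the path in \eqref{e:almost} when its norm first reaches $s + r - 2$ or more. The last unit cube centred in $\mathcal{Z}$ that it visits has a centre $z$ with $|z| \le s$, and after its last visit the path is $\ell'$-open. In $\R^d$ the exit point is itself $\ell'$-open by continuity; in $\Z^d$ we start one step later. In both cases, for some $z' \in \Z^d$ within distance $1$ of $\mathcal{Z}$, an $\ell'$-open path joins $z' + \Lambda_{1/2}$ to a point at distance at least $r-3$ from $z'$. By stationarity $21^d N \, \theta_{R'}(\ell') \ge 1/(2N)$, which suffices for large $u$.
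\end{proof}

\subsection{Iteration of the inequality}

\begin{lemma}
\label{l:iter}
Let $\ell \ge -\ell_\ast$, and suppose that for some $A > 0$ we have $\theta_R(\ell) \ge R^{-A}$ for arbitrarily large $R$. Then $\theta(\ell + C_\delta u^{-\delta}) \ge e^{-u}$ for all $u \ge u_1$, where $C_\delta = 2\sum_{j \ge 1} 2^{-j\delta}$.
\end{lemma}

\begin{proof}
Take such an $R$, large in terms of $u$ and $A$, and choose $k \ge 1$ with $A \log R \le 2^k u \le 2A \log R$. Apply Proposition \ref{p:step} successively with the parameters $2^k u, 2^{k-1}u, \ldots, 2u$. In total the level increases by at most $C_\delta u^{-\delta}$, and the radius is divided by
\[ \exp\Big( 4 \sum_{j=1}^k (2^j u)^{1-\delta} \Big) \le \exp\big( C (A \log R)^{1-\delta} \big) \le \sqrt{R} . \]
Hence $\theta_{\sqrt{R}}(\ell + C_\delta u^{-\delta}) \ge e^{-u}$. Let $R \to \infty$.
\end{proof}

\subsection{Bootstrapping and non-triviality}
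Let $\bar\kappa \ge \kappa$ be either $\bar\kappa(r) = C_0 (\log(2+r))^{-\gamma}$ or, if $K(x) = O(|x|^{-\alpha})$, a constant multiple of $(1+r)^{-\alpha}$. In the second case we take $\gamma = 2$ in this subsection.

\begin{proposition}[Bootstrapping]
\label{p:boot}
There is a $C_1 > 0$ such that the following holds. Let $r_0 \ge 10$ be an integer and suppose that $(2r_0^2+1)^d \, \theta_{r_0}(\ell') \le 1/2$. Then for every $\ell < \ell' - C_1 (\log r_0)^{(1-\gamma)/2}$ there is a $c > 0$ such that, for all large $R$,
\[ \theta_R(\ell) \le \exp\Big( - c R \Big/ \int_0^R \bar\kappa \Big) . \]
On $\Z^d$ the same is true for $\ast$-paths, meaning paths with steps of sup-norm one.
\end{proposition}

\begin{proof}
By monotonicity we may assume that all radii are integers. An \textit{$R$-arm} is a path in $\Lambda_R$ from $\Lambda_{1/2}$ to $\partial \Lambda_R$. The \textit{energy} of a finitely supported probability measure $\mu$ on $\T$ is $\iint K(x-y) \, d\mu(x) d\mu(y)$. Define
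\[ Y(R,w) = \sup_{\pi} \, \inf_{\mu} \int f \, d\mu , \]
where $\pi$ ranges over $R$-arms and $\mu$ over such measures supported on $\pi$ with energy at most $w$. Let $Y_z(R,w)$ be the translate of this variable by $z \in \Z^d$. Note that $Y(R,1) = \sup_\pi \min_\pi f$, and that an $\ell$-open $R$-arm forces $Y(R,w) \ge -\ell$.

If every $R$-arm supports a measure of energy at most $w$, then $Y(R,w)$ is finite and is a Lipschitz function of $f|_{\Lambda_R}$. Moreover, adding a Cameron--Martin function $h$ to $f$ changes it by at most $\sqrt{w}$ times the Cameron--Martin norm of $h$. By Lemma \ref{l:conc}, for $s \ge 0$,
\begin{equation}
\label{e:conc}
\P[Y(R,w) > y] \le 1/2 \quad \implies \quad \P[Y(R,w) > y + s] \le e^{-s^2/(2w)} .
\end{equation}

\smallskip
\noindent \textit{Step 1: Changing scale.} We claim that, for $r \ge 10$ and $R \ge r^2$,
\begin{equation}
\label{e:scale}
Y(R,w') \le \max_{z \in \Lambda_R \cap \Z^d} Y_z(r,w) , \quad \text{where } R w' = \Big(1 + \frac{C}{\log r}\Big) r w + C \int_{\sqrt{r}}^R \bar\kappa .
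\end{equation}
Put $g = \lceil r/\log r \rceil$, $m = r + g$ and $n = \lfloor R/m \rfloor$, and let $\pi$ be an $R$-arm. Let $y_0$ be its first point and $z_0 = 0$. For $1 \le i < n$ let $y_i$ be its last point of norm $im$, and choose $z_i \in \Z^d$ of norm $im$ with $y_i \in z_i + \Lambda_{1/2}$. Following $\pi$ from $y_i$ until it hits $z_i + \partial \Lambda_r$ gives a translated $r$-arm $\pi_i$ contained in $\{im \le |x| \le im + r\}$. For $i < j$, the arms $\pi_i$ and $\pi_j$ are at distance at least $g + (j-i-1)m$. Hence, if $\mu_i$ is supported on $\pi_i$ and has energy at most $w$, the average of the $\mu_i$ has energy at most
\[ \frac{w}{n} + \frac{2}{n} \sum_{j=0}^{n-2} \bar\kappa(g + jm) \le \frac{w}{n} + \frac{2}{nm} \Big( m \bar\kappa(g) + \int_g^R \bar\kappa \Big) . \]
We have $R/n \le (1 + C/\log r) r$ and $g \ge \sqrt{r}$. For each of our choices of $\bar\kappa$, direct computation gives $m \bar\kappa(g) \le C \int_{\sqrt{r}}^{r^2} \bar\kappa$. So the energy is at most $w'$, and choosing each $\mu_i$ nearly optimal proves \eqref{e:scale}.

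\smallskip
\noindent \textit{Step 2: Induction.} Let $R \ge r_0^4$. Put $r_j = r_0^{2^j}$ for $j \le k$, where $k \ge 1$ is chosen so that $r_k^2 \le R < r_k^4$, and put $r_{k+1} = R$. Let $w_0 = 1$, and define $w_{j+1}$ from $w_j$ by \eqref{e:scale} with the radii $r_j$ and $r_{j+1}$. The sum $\sum_j 1/\log r_j$ is bounded, and no point lies in more than two of the intervals $(\sqrt{r_j}, r_{j+1})$. Therefore, with $C$ independent of $r_0$ and $R$,
\begin{equation}
\label{e:energy}
w_j \le \frac{C}{r_j} \Big( r_0 + \int_0^{r_j} \bar\kappa \Big) \le C (\log r_j)^{-\gamma} , \qquad 1 \le j \le k+1 .
\end{equation}
By \eqref{e:scale}, the hypothesis and a union bound, $\P[Y(r_1,w_1) > -\ell'] \le 1/2$. For $1 \le j \le k$ let
\[ s_j = \big( 2 w_j \log (2(2r_{j+1}+1)^d) \big)^{1/2} \le C (\log r_j)^{(1-\gamma)/2} . \]
Using \eqref{e:conc}, \eqref{e:scale} and a union bound inductively, we get
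\[ \P\big[ Y(r_{j+1},w_{j+1}) > -\ell' + s_1 + \cdots + s_j \big] \le 1/2 . \]
Since $\gamma > 1$, $\sum_j s_j \le C_1 (\log r_0)^{(1-\gamma)/2}$. A last application of \eqref{e:conc} gives $\theta_R(\ell) \le e^{-c/w_{k+1}}$ with $c > 0$ independent of $R$, and we conclude by the first inequality in \eqref{e:energy}. Nothing changes for $\ast$-paths.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nontriv}]
Take $r_0 = 10$. Since $\theta_{r_0}(\ell') \le \P[\sup_{\Lambda_{1/2}} f \ge -\ell']$, the hypothesis of Proposition \ref{p:boot} holds if $\ell'$ is negative enough. So $\ell_c > -\infty$.

The same argument for $-f$ shows that, if $\ell$ is large, the probability that $\{f + \ell < 1\}$ contains a path (a $\ast$-path if $\T = \Z^d$) from a given unit cube to distance $R$ decays faster than any power of $R$. Consider the rectangles $[0,2^{k+1}] \times [0,2^k]$ and $[0,2^k] \times [0,2^{k+1}]$ in a coordinate plane. By planar duality and the Borel--Cantelli lemma, all but finitely many of them are crossed in the long direction by $\{f + \ell > 0\}$. These crossings form an unbounded connected set, so $\ell_c < \infty$.
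\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\ell < \ell' < \ell_c$. If $\theta_R(\ell') \ge R^{-A}$ for some $A$ and arbitrarily large $R$, then Lemma \ref{l:iter} with large $u$ shows that $\theta$ is positive at a level below $\ell_c$, which is absurd. So $\theta_R(\ell')$ decays faster than any power of $R$. Hence Proposition \ref{p:boot} applies with $r_0$ as large as we like, and in particular its conclusion holds at the level $\ell$. Evaluating $\int_0^R \bar\kappa$ gives \eqref{e:log} and \eqref{e:poly}.

Now let $\ell \in (\ell_c,\ell_c+1)$ and $\ell_\ast = |\ell_c|$. The hypothesis of Lemma \ref{l:iter} holds at the level $(\ell + \ell_c)/2$, where $\theta$ is positive. Taking $u = \max\{u_1, (2C_\delta/(\ell - \ell_c))^{1/\delta}\}$ gives the second item with $c_3 = 1/\delta$.
\end{proof}

\section{Proof of the boosting proposition}
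\label{s:boost}

In this section constants depend only on $\ell_\ast$ and the law of $f$, and $u$ is taken large in terms of these. We may assume that $\gamma \le 2$. Set $\omega = (\gamma-1)/30$, define $M$ by $u = M^{1-\omega/2}$, and let
\[ U = M^{1-\omega} , \qquad t = M^{-1/2+2\omega} , \qquad L = e^{U} . \]
Since $\gamma(1-\omega) \ge 1 + \omega$, Assumption \ref{a:main} gives
\begin{equation}
\label{e:kappa}
M^2 \kappa(L) \le C U \qquad \text{and} \qquad M \kappa(L) \le C M^{-\omega} .
\end{equation}

\subsection{The tilted measure}
Choose unit vectors $(v_x)_{x \in V}$ in some $\R^n$ with $\langle v_x, v_{x'} \rangle = K(x-x')$. Under $\G$, the family $(\langle v_x, \cdot \rangle)_{x \in V}$ has the law of $f|_V$. Define the threshold
\[ T(y) = \min_{\pi \in \Pi} \max_{x \in \pi} \big( - \langle v_x, y \rangle \big) , \qquad y \in \R^n , \]
so that $\G[T \le \ell] \ge e^{-u}$. Let $S(y)$ be the first point $x \in V$, in some fixed order, with $\langle v_x,y \rangle = -T(y)$. The function $T$ is Lipschitz, and $\nabla T = -v_S$ outside finitely many hyperplanes.

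\smallskip
Let $\ell_1$ maximise the upper semicontinuous function $s \mapsto e^{-Ms/2} \G[T \le s]$ on $[\ell,\infty)$. Then
\begin{equation}
\label{e:level}
\ell \le \ell_1 \le \ell + 2u/M \quad \text{and} \quad \G[T \le \ell_1 + s] \le e^{Ms/2} \G[T \le \ell_1] \ \text{ for } s \ge 0 .
\end{equation}
Define
\[ F = e^{-M(T - \ell_1)_+} \qquad \text{and} \qquad a = \nabla \log F = M \id_{\{T > \ell_1\}} v_S . \]
By \eqref{e:level} and the inequality $F \log (1/F) \le 2F^{3/4}$,
\begin{equation}
\label{e:start}
\int F \log(1/F) \, d\G \le 2 \int_0^\infty \tfrac34 e^{-3s/4} \, \G[T \le \ell_1 + s/M] \, ds \le 6 \, \G[T \le \ell_1] \le 6 \int F \, d\G .
\end{equation}

Let $(P_\tau)_{\tau \ge 0}$ be the Ornstein--Uhlenbeck semigroup, and let $\mu_\tau$ be the probability measure proportional to $(P_\tau F) \G$. We write
\[ Z = P_t F \in (0,1] , \qquad W = \log(1/Z) , \qquad b = \nabla \log Z , \qquad \mu = \mu_t . \]
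Since $\nabla P_t F = e^{-t} P_t(Fa)$, we have
\begin{equation}
\label{e:b}
b = M \sum_{x \in V} m_x v_x , \quad \text{with functions } m_x \ge 0 \text{ such that } \sum_{x \in V} m_x \le 1 .
\end{equation}
Explicitly, $m_x = e^{-t} P_t(F \id_{\{T > \ell_1, S = x\}})/Z$. Lemma \ref{l:grad} and the bound $1 - e^{-2t} \ge t$ give
\begin{equation}
\label{e:bW}
\|b\|^2 \le 2W/t .
\end{equation}

\subsection{Stability under noise}
The trivial bound $\|a\| \le M$ would only give $\int W d\mu \le 6 + M^2 t$, which is far larger than $u$. We improve on it using the fact that the field is bounded above at $S$.

\begin{lemma}
\label{l:stable}
$\int W \, d\mu \le CU$.
\end{lemma}

\begin{proof}
Let $J(\tau) = \int \|\nabla \log P_\tau F\|^2 d\mu_\tau$. By \eqref{e:start} and Lemma \ref{l:lsi}, $\int W d\mu \le 6 + \int_0^t J(\tau) \, d\tau$.

Fix $\tau \in (0,t]$ and put $\rho = e^{-\tau} \ge 1/2$ and $\sigma = (1-\rho^2)^{1/2} \ge \sqrt{\tau}$. Let $X \sim \mu_0$, let $\xi \sim \G$ be independent of $X$, and let $X' = \rho X + \sigma \xi$. Then $X' \sim \mu_\tau$ and $\nabla \log P_\tau F(X') = \rho \, \E[a(X) \mid X']$. Let $(X_1,\xi_1)$ and $(X_2,\xi_2)$ be conditionally independent copies of $(X,\xi)$ given $X'$, and write $a_i, S_i, T_i$ for the values of $a, S, T$ at $X_i$. Then
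\[ J(\tau) \le \E \langle a_1, a_2 \rangle . \]

Put $z = M^{1/4-2\omega}$. Let $\chi$ equal $1$ on $(-\infty,z]$, vanish on $[z+1,\infty)$, and be linear in between. Given $X'$ and $X_1$, the vector $\zeta = (X_2 - \rho X')/\sigma$ has density proportional to $F(\rho X' + \sigma \zeta) e^{-\|\zeta\|^2/2}$. Write $\zeta_1 = \langle v_{S_1}, \zeta \rangle$. Integration by parts in the direction $v_{S_1}$ gives
\[ \sigma \, \E\big[ \chi(\zeta_1) \langle v_{S_1}, a_2 \rangle \,\big|\, X', X_1 \big] = \E\big[ \zeta_1 \chi(\zeta_1) - \chi'(\zeta_1) \,\big|\, X', X_1 \big] \le z + 2 . \]
Inserting $1 = \chi(\zeta_1) + (1 - \chi(\zeta_1))$, we obtain
\begin{equation}
\label{e:J}
J(\tau) \le \frac{M(z+2)}{\sigma} + M^2 \, \E\big[ |K(S_1 - S_2)| \id_{A} \big] , \qquad A = \{T_1 > \ell_1, \, \zeta_1 > z\} .
\end{equation}
From $X' = \rho X_i + \sigma \xi_i$ we find that $\zeta = \sigma X_1 + (\sigma^2 \xi_1 - \xi_2)/\rho$. On $A$ we have $\langle v_{S_1}, X_1 \rangle = -T_1 \le \ell_\ast \le z/2$, and so $|\langle v_{S_1}, \xi_i \rangle| \ge z/8$ for some $i \in \{1,2\}$.

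Let $r = \exp(z^2/(512d))$. If $A$ occurs and $|S_1 - S_2| \le r$, then for some $i$,
\[ \max\{ |\langle v_x, \xi_i \rangle| : x \in V, \, |x - S_i| \le r \} \ge z/8 . \]
Each $\xi_i$ has law $\G$ and is independent of $S_i$. By stationarity and Lemma \ref{l:conc}, this event has probability at most $Cr^d e^{-z^2/256} \le Ce^{-z^2/512}$. If instead $|S_1 - S_2| > r$, then $|K(S_1 - S_2)| \le \kappa(r) \le Cz^{-2\gamma}$. So \eqref{e:J} gives $J(\tau) \le C(Mz/\sqrt{\tau} + M^2 z^{-2\gamma})$, and
\[ \int_0^t J(\tau) \, d\tau \le C\big( Mz\sqrt{t} + M^2 t z^{-2\gamma} \big) \le C \big( M^{1-\omega} + M^{1-5\omega} \big) , \]
where we used $\gamma = 1 + 30\omega \le 2$.
\end{proof}

\subsection{Localisation}
We now replace $\mu$ by a measure with a logarithmic Sobolev inequality, changing the logarithmic gradient only slightly.

\begin{lemma}
\label{l:local}
There is a probability measure $\mu_\ast = \psi \G$, with $\psi$ compactly supported and in the Sobolev space $W^{1,1}$, such that:
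\begin{enumerate}
\item $\nabla \psi = (b + w)\psi$ for a vector field $w$, and $\int (\|w\|^2 + W) \, d\mu_\ast \le CU$.
\item $\Ent_{\mu_\ast}(\phi^2) \le (8/t) \int \|\nabla \phi\|^2 d\mu_\ast$ for every smooth $\phi : \R^n \to \R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{E}(g) = \int (\|\nabla g\|^2 + Wg^2) \, d\mu$ and $\mathcal{J}(g) = \mathcal{E}(g) - (t/8) \Ent_\mu(g^2)$. We minimise $\mathcal{J}$ over $g \in H^1_0(\mathcal{B})$ with $\int g^2 d\mu = 1$, where $\mathcal{B} \subset \R^n$ is a ball. By Lemma \ref{l:stable}, cutting off the constant function shows that the infimum $j$ is at most $CU$ if $\mathcal{B}$ is large enough.

For such a $g$, let $\psi = g^2 Z / \int Z d\G$ be the density of $g^2 \mu$ with respect to $\G$. Since $Z \le 1$, we have $\log g^2 \le \log \psi + W$. Lemma \ref{l:lsi} and \eqref{e:bW} then give
\[ \Ent_\mu(g^2) \le \Ent_\G(\psi) + \int W g^2 d\mu \le \int \big( 4\|\nabla g\|^2 + \|b\|^2 g^2 + Wg^2 \big) d\mu \le \frac{4}{t} \mathcal{E}(g) . \]
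Hence $\mathcal{J} \ge \mathcal{E}/2$, and minimising sequences are bounded in $H^1_0(\mathcal{B})$. This space embeds compactly in $L^p(\mathcal{B})$ for some $p > 2$, so there is a minimiser $g$, and $\mathcal{E}(g) \le CU$. Put $\mu_\ast = g^2 \mu$ and $w = 2\id_{\{g \neq 0\}} \nabla g/g$. This proves the first item.

By homogeneity, $\mathcal{Q}(h) := \mathcal{J}(h) - j \int h^2 d\mu \ge 0$ for all $h \in H^1_0(\mathcal{B})$, with equality at $h = g$. Differentiating $\mathcal{Q}(g(1 + s\phi^2))$ at $s = 0$ gives
\begin{equation}
\label{e:EL}
\int \Big( \langle \nabla g, \nabla(g\phi^2) \rangle + \big( W - \tfrac{t}{8} \log g^2 - j \big) g^2 \phi^2 \Big) d\mu = 0 .
\end{equation}
We also have the identities
\begin{align*}
\|\nabla(g\phi)\|^2 & = g^2 \|\nabla \phi\|^2 + \langle \nabla g, \nabla(g\phi^2) \rangle , \\
\Ent_\mu(g^2\phi^2) & = \Ent_{\mu_\ast}(\phi^2) + \int g^2 \phi^2 \log g^2 \, d\mu .
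\end{align*}
Together with \eqref{e:EL} they yield $0 \le \mathcal{Q}(g\phi) = \int \|\nabla \phi\|^2 d\mu_\ast - (t/8) \Ent_{\mu_\ast}(\phi^2)$.
\end{proof}

\subsection{Rare events are unpredictable}
The next lemma is a form of hypercontractivity for $\mu_\ast$. We prove it by a variant of Herbst's argument.

\begin{lemma}
\label{l:hyper}
Let $X \sim \mu_\ast$ and $\xi \sim \G$ be independent, and let $\sigma^2 \ge t$. For every measurable $m : \R^n \to [0,1]$,
\[ \E\big[ \E[m(X) \mid X + \sigma \xi]^2 \big] \le \E[m(X)]^{1 + t^2/36} . \]
\end{lemma}

\begin{proof}
We may assume that $p = \E[m(X)] > 0$. Write the conditional expectation as $q(X + \sigma\xi)$ with $0 \le q \le 1$, and let $\phi(y) = \E[q(y + \sigma\xi)]$. Then $\phi$ is smooth and positive, $\int \phi \, d\mu_\ast = p$, and $\|\nabla \log \phi\|^2 \le (2/t) \log(1/\phi)$ by Lemma \ref{l:grad}. Applying the second item of Lemma \ref{l:local} to $\phi^{k/2}$, for $k \in [1,2]$, gives
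\[ \Ent_{\mu_\ast}(\phi^k) \le \frac{4k^2}{t^2} \int \phi^k \log(1/\phi) \, d\mu_\ast . \]
In terms of $N(k) = -\log \int \phi^k d\mu_\ast \ge 0$, this says that $N - kN' \le 4k^2 t^{-2} N'$. So $N' \ge t^2 N/18$ on $[1,2]$, and $\int \phi^2 d\mu_\ast \le p^{1 + t^2/18}$. Finally,
\[ \E[q(X + \sigma\xi)^2] = \E[m(X) \phi(X)] \le p^{1/2} \Big( \int \phi^2 d\mu_\ast \Big)^{1/2} \le p^{1 + t^2/36} . \qedhere \]
\end{proof}

\subsection{Removing the drift}

\begin{proof}[Proof of Proposition \ref{p:boost}]
Partition $\R^d$ into a grid of cubes $Q$ of side $L$. With $m_x$ as in \eqref{e:b}, put $m_Q = \sum_{x \in V \cap Q} m_x$ and $p_Q = \int m_Q \, d\mu_\ast$, so that $\sum_Q p_Q \le 1$. Call $Q$ \textit{heavy} if $p_Q > 1/L$, and \textit{light} otherwise. Split the sum in \eqref{e:b} accordingly as $b = b^{\mathrm{h}} + b^{\mathrm{l}}$. Let $D$ be the union of the unit cubes that meet the $L$-neighbourhood of a heavy cube. There are at most $L$ heavy cubes, so $D$ consists of at most $L(3L+2)^d \le e^{CU}$ unit cubes.

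\smallskip
Let $X \sim \mu_\ast$, and let $X_s = sX + \beta_s$, $s \in [0,1]$, where $\beta$ is an independent standard Brownian bridge in $\R^n$. By Lemma \ref{l:follmer} there is a Brownian motion $B$ in the filtration of $(X_s)$ such that
\[ X = B_1 + \int_0^1 \E[ (b + w)(X) \mid X_s ] \, ds . \]
We remove the heavy part of the drift up to time $1-t$. That is, we put
\[ \Delta = \int_0^{1-t} \E[ b^{\mathrm{h}}(X) \mid X_s ] \, ds \qquad \text{and} \qquad Y = X - \Delta = B_1 + \int_0^1 h_s \, ds , \]
where $h_s = \E[(b^{\mathrm{l}} + w)(X) \mid X_s]$ for $s \le 1-t$ and $h_s = \E[(b + w)(X) \mid X_s]$ for $s > 1-t$.

\smallskip
\noindent \textit{Step 1: The remaining drift is small.} Fix $s \in (0,1-t]$ and let $q_Q = \E[m_Q(X) \mid X_s]$. The variable $X_s/s$ is the sum of $X$ and an independent Gaussian vector with covariance $(1-s)/s \ge t$ times the identity. By Lemma \ref{l:hyper},
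\[ \sum_{Q \text{ light}} \E[q_Q^2] \le \sum_{Q \text{ light}} p_Q^{1 + t^2/36} \le L^{-t^2/36} = \exp(-M^{3\omega}/36) . \]
We have $|\langle v_x, v_{x'} \rangle| \le \kappa(L)$ unless $x$ and $x'$ lie in equal or adjacent cubes. Expanding the square and using \eqref{e:kappa},
\[ \E \big\| \E[ b^{\mathrm{l}}(X) \mid X_s ] \big\|^2 \le M^2 \Big( \kappa(L) + 3^d \sum_{Q \text{ light}} \E[q_Q^2] \Big) \le CU . \]
By \eqref{e:bW} and Lemma \ref{l:local}, also $t \, \E\|b(X)\|^2 + \E\|w(X)\|^2 \le CU$. Jensen's inequality now gives
\begin{equation}
\label{e:drift}
\E \int_0^1 \|h_s\|^2 ds \le CU .
\end{equation}

\smallskip
\noindent \textit{Step 2: The removed drift is small outside $D$.} By \eqref{e:b}, almost surely $|\langle v_x, \Delta \rangle| \le M\kappa(L)$ for all $x \in V \setminus D$. With the convention $\max \emptyset = -\infty$, define
\[ T^D(y) = \min_{\pi \in \Pi} \max_{x \in \pi \setminus D} \big( -\langle v_x, y \rangle \big) , \qquad \ell_2 = \ell_1 + M\kappa(L) , \qquad F^D = e^{-M(T^D - \ell_2)_+} . \]
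Then $F^D(y - e^{-t}\Delta) \ge F(y)$ for every $y \in \R^n$, and hence $P_t F^D(Y) \ge P_t F(X) = e^{-W(X)}$.

\smallskip
\noindent \textit{Step 3: Conclusion.} Apply the second item of Lemma \ref{l:follmer} to $\Phi = \log P_t F^D$. Using Step 2, Lemma \ref{l:local} and \eqref{e:drift}, we get
\[ \log \int F^D d\G = \log \int P_t F^D d\G \ge - \E[W(X)] - \frac12 \E \int_0^1 \|h_s\|^2 ds \ge -CU . \]
On the other hand, $\int F^D d\G \le \G[T^D \le \ell_2 + u/M] + e^{-u}$, and $U = o(u)$. So
\[ \G[T^D \le \ell_2 + u/M] \ge e^{-CU} . \]
By \eqref{e:kappa} and \eqref{e:level}, $\ell_2 + u/M \le \ell + CM^{-\omega/2} \le \ell + Cu^{-\omega/2}$. Since also $U \le u^{1-\omega/2}$, the proposition holds with $\delta = \omega/3$.
\end{proof}

\appendix

\section{Standard facts about Gaussian measures}

\begin{lemma}[Concentration; {\cite{bor75}}]
\label{l:conc}
Let $Y$ be a measurable function of a continuous Gaussian field on a compact set, and suppose that $Y$ is $\lambda$-Lipschitz in Cameron--Martin directions. If $\P[Y > y] \le 1/2$, then $\P[Y > y + s] \le e^{-s^2/(2\lambda^2)}$ for all $s \ge 0$. In particular $\P[\sup_{\Lambda_1} |f| \ge s] \le Ce^{-s^2/4}$.
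\end{lemma}

\begin{lemma}[Logarithmic Sobolev inequality and entropy dissipation; {\cite[Chapter 5]{bgl14}}]
\label{l:lsi}
For every locally $W^{1,1}$ probability density $\psi$ with respect to $\G$,
\[ \Ent_\G(\psi) \le \frac12 \int_{\{\psi > 0\}} \frac{\|\nabla \psi\|^2}{\psi} \, d\G . \]
If $F$ is positive and bounded and $\log F$ is Lipschitz, then
\[ \Ent_\G(F) - \Ent_\G(P_t F) = \int_0^t \int \frac{\|\nabla P_\tau F\|^2}{P_\tau F} \, d\G \, d\tau . \]
\end{lemma}

\begin{lemma}[Gradient bound]
\label{l:grad}
Let $q : \R^n \to [0,1]$ be measurable and not almost everywhere zero, let $\sigma > 0$, and let $\phi(y) = \int q(y + \sigma\xi) \, d\G(\xi)$. Then $\|\nabla \log \phi\|^2 \le 2\sigma^{-2} \log(1/\phi)$.
\end{lemma}
\begin{proof}
The vector $v = \sigma \nabla \log \phi(y)$ is the mean of the probability measure $\nu$ with density $q(y + \sigma \, \cdot)/\phi(y) \le 1/\phi(y)$ with respect to $\G$. By Jensen's inequality, $e^{\|v\|^2} \le \int e^{\langle v, \xi \rangle} d\nu(\xi) \le e^{\|v\|^2/2}/\phi(y)$.
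\end{proof}

\begin{lemma}[F\"ollmer's drift; {\cite{fol85,leh13}}]
\label{l:follmer}
$\,$
\begin{enumerate}
\item Let $X \sim \psi\G$, where $\psi \in W^{1,1}$ is compactly supported and $\E\|\nabla \log \psi(X)\|^2 < \infty$. Let $X_s = sX + \beta_s$ for an independent standard Brownian bridge $\beta$. Then
\[ X_s - \int_0^s \E[ \nabla \log \psi(X) \mid X_r ] \, dr , \qquad s \in [0,1] , \]
is a Brownian motion in the filtration of $(X_s)$.
\item Let $B$ be a Brownian motion in some filtration, and let $h$ be progressively measurable with $\E \int_0^1 \|h_s\|^2 ds < \infty$. Then the law of $Y = B_1 + \int_0^1 h_s \, ds$ has relative entropy at most $\frac12 \E \int_0^1 \|h_s\|^2 ds$ with respect to $\G$. Consequently, for every measurable $\Phi$ that is bounded above,
\[ \log \int e^{\Phi} d\G \ge \E[\Phi(Y)] - \frac12 \E \int_0^1 \|h_s\|^2 ds . \]
\end{enumerate}
\end{lemma}

\begin{thebibliography}{KLLM24}

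\bibitem[AB87]{ab87} M. Aizenman and D. Barsky. Sharpness of the phase transition in percolation models. \textit{Comm. Math. Phys.} 108, 1987.

\bibitem[BGL14]{bgl14} D. Bakry, I. Gentil and M. Ledoux. \textit{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Bor75]{bor75} C. Borell. The Brunn--Minkowski inequality in Gauss space. \textit{Invent. Math.} 30, 1975.

\bibitem[Cha14]{cha14} S. Chatterjee. \textit{Superconcentration and Related Topics}. Springer, 2014.

\bibitem[CMN26]{cmn26} A. Chiarini, S. Muirhead and M. Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.

\bibitem[DGRS23]{dgrs23} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \textit{Duke Math. J.} 172, 2023.

\bibitem[DRT19]{drt19} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \textit{Ann. of Math.} 189, 2019.

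\bibitem[Eld18]{eld18} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \textit{Geom. Funct. Anal.} 28, 2018.

\bibitem[F\"ol85]{fol85} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \textit{Stochastic Differential Systems}, Springer, 1985.

\bibitem[Fri99]{fri99} E. Friedgut. Sharp thresholds of graph properties, and the $k$-SAT problem. With an appendix by J. Bourgain. \textit{J. Amer. Math. Soc.} 12, 1999.

\bibitem[GRS22]{grs22} S. Goswami, P.-F. Rodriguez and F. Severo. On the radius of Gaussian free field excursion clusters. \textit{Ann. Probab.} 50, 2022.

\bibitem[KK07]{kk07} J. Kahn and G. Kalai. Thresholds and expectation thresholds. \textit{Combin. Probab. Comput.} 16, 2007.

\bibitem[KKL88]{kkl88} J. Kahn, G. Kalai and N. Linial. The influence of variables on Boolean functions. In \textit{Proc. 29th FOCS}, 1988.

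\bibitem[KLLM24]{kllm24} P. Keevash, N. Lifshitz, E. Long and D. Minzer. Hypercontractivity for global functions and sharp thresholds. \textit{J. Amer. Math. Soc.} 37, 2024.

\bibitem[KVV04]{kvv04} R. Kannan, S. Vempala and A. Vetta. On clusterings: good, bad and spectral. \textit{J. ACM} 51, 2004.

\bibitem[Leh13]{leh13} J. Lehec. Representation formula for the entropy and functional inequalities. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 2013.

\bibitem[Men86]{men86} M. Menshikov. Coincidence of critical points in percolation problems. \textit{Soviet Math. Dokl.} 33, 1986.

\bibitem[MRV23]{mrv23} S. Muirhead, A. Rivera and H. Vanneuville, with L. K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. arXiv:2010.11770.

\bibitem[MS24]{ms24} S. Muirhead and F. Severo. Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities. arXiv:2206.10723.

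\bibitem[Mui23]{mui23} S. Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. arXiv:2302.06309.

\bibitem[Mui24]{mui24} S. Muirhead. Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. arXiv:2206.10724.

\bibitem[MV20]{mv20} S. Muirhead and H. Vanneuville. The sharp phase transition for level set percolation of smooth planar Gaussian fields. arXiv:1806.11545.

\bibitem[Rot81]{rot81} O. Rothaus. Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators. \textit{J. Funct. Anal.} 42, 1981.

\bibitem[Sev22]{sev22} F. Severo. Sharp phase transition for Gaussian percolation in all dimensions. arXiv:2105.05219.

\bibitem[Szn15]{szn15} A.-S. Sznitman. Disconnection and level-set percolation for the Gaussian free field. \textit{J. Math. Soc. Japan} 67, 2015.

\end{thebibliography}

\end{document}
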